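# On the Invariant Densities of Smooth Piecewise Expanding Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the absolutely continuous invariant probability measures (acips) of piecewise expanding maps of the square. Such measures are known to exist when the map is piecewise real-analytic, and they can fail to exist when it is piecewise $C^r$ with $r$ finite. We settle the $C^\infty$ case in the negative. We construct a piecewise $C^\infty$ expanding map, on a finite partition into rectangles, for which the time averages of almost every orbit converge to the same Dirac mass. A variant has infinitely many ergodic acips. Both maps can be taken in any non-quasi-analytic Denjoy–Carleman class, and in particular in any Gevrey class of order larger than one. Conversely, we prove that in a quasi-analytic class there are always finitely many ergodic acips, whose basins cover almost every point. Quasi-analyticity is therefore the exact threshold for the Lasota–Yorke theorem in the plane.

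## 1 Introduction

Piecewise expanding maps are among the simplest models of deterministic chaos. Their statistical study begins with an absolutely continuous invariant probability measure (acip). On the interval, Lasota and Yorke [12] proved that every piecewise $C^2$ expanding map has one. In higher dimension, the discontinuities may cut small sets faster than the branches enlarge them, and one asks how much regularity prevents this.

A first group of results, due to Keller [10], Góra and Boyarsky [7] and Saussol [13], gives existence when the expansion is strong compared with the geometry of the partition. Cowieson [5] obtained it for generic maps. Without such hypotheses, Buzzi [2] and Tsujii [14] proved existence for piecewise real-analytic maps of the plane, and Tsujii [16] proved it for piecewise affine maps in every dimension. In the opposite direction, Tsujii [15] constructed, for each finite $r$, a piecewise $C^r$ expanding map of the plane with an open set of points whose time averages converge to a Dirac mass. Buzzi [3] then gave $C^r$ maps with no acip and with infinitely many. All these examples have finite smoothness. To our knowledge, the $C^\infty$ case has remained open since then.

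In this paper we solve that problem and determine, among the Denjoy–Carleman classes, exactly where existence breaks down. Part of the motivation comes from piecewise *contracting* maps. Catsigeras, Guiraud, Meyroneinc and Ugalde [4] showed that an attractor which avoids the discontinuities is periodic, whereas one which meets them can behave in a way that the branches do not suggest. In their Example 4.2, orbits make longer and longer excursions around a countable loop that touches the discontinuity set, described by what they call a ghost orbit. In their Example 5.1, which builds on [11], a single cut through the attractor produces positive entropy out of two contractions. We use a loop that resembles theirs run backwards, place it inside one discontinuity line, and use that line to produce trapping out of expanding branches.

Defeating expansion by cutting a set and stacking its parts is the idea of [15, 3]. Here we make it work at arbitrarily small scales. The loop is approached by isolated cycles, each of which carries a trap whose size can be chosen freely, and each trap leaks into the next one. This freedom removes every restriction on the smoothness except quasi-analyticity.

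Section 2 fixes the terminology, and Section 3 states the theorems. The examples are built and analysed in Section 4. Section 5 treats the quasi-analytic classes, and Section 6 discusses what is left open. The more technical proofs are collected in the Appendix.

## 2 Definitions

**Definition 2.1. Regularity class.** Let $M=(M_k)_{k\ge0}$ be a sequence of positive numbers. A $C^\infty$ map is *of class* $C\{M\}$ if, on each compact subset of its domain, its partial derivatives of order $k$ are bounded by $Ch^kM_k$, with $C$ and $h$ independent of $k$. We call $M$ *regular* if $M_0=1$ and $M_k/k!$ is non-decreasing and log-convex.

The condition that will matter is
$$\sum_{k\ge1}\frac{M_{k-1}}{M_k}<\infty. \tag{1}$$
For regular $M$, the class contains the analytic maps and is stable under composition and local inversion [1, Section 4]. By the Denjoy–Carleman theorem [8, Section 1.3], condition (1) then fails exactly when the class is *quasi-analytic*. This means that a function of the class on an interval is determined by its Taylor series at one point.

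The analytic class $M_k=k!$ is quasi-analytic. The Gevrey classes $M_k=(k!)^s$, $s>1$, satisfy (1). The sequence $M_k=\prod_{j\le k}j\log^s(j+2)$, $s\ge0$, satisfies (1) if and only if $s>1$.

An *arc* of class $C\{M\}$ is the image of a compact interval under an injective immersion of that class, defined on a neighbourhood of the interval.

**Definition 2.2. Piecewise expanding map.** Let $X=[-2,2]^2$. A map $f:X\to X$ is *piecewise expanding of class* $C\{M\}$ if there are finitely many disjoint open sets $X_i\subset X$, called *pieces*, such that:

1) The set $\Delta:=X\setminus\bigcup_iX_i$ is a finite union of arcs of class $C\{M\}$.

2) Each $f|_{X_i}$ extends to a diffeomorphism $f_i$ of class $C\{M\}$, called a *branch*, from a neighbourhood of $\overline{X_i}$ onto its image.

3) There is $\theta>1$ such that $\|Df_i(p)u\|\ge\theta\|u\|$ for all $i$, all $p\in\overline{X_i}$ and all vectors $u$.

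Preimages of Lebesgue null sets are null. Hence the set $\widetilde X$ of points whose orbit avoids $\Delta$ has full measure, and the values of $f$ on $\Delta$ play no role.

**Definition 2.3. Basin.** The *basin* of a probability measure $\mu$ is the set of points $p\in\widetilde X$ such that $\frac1n\sum_{t<n}\delta_{f^t(p)}$ converges weakly to $\mu$.

## 3 On the existence of invariant densities

Our main result shows that smooth expanding branches can coexist with a countable attractor.

**Theorem 3.1.** *Let $M$ satisfy (1). There is a piecewise expanding map of class $C\{M\}$, whose pieces are rectangles, such that Lebesgue almost every point belongs to the basin of $\delta_{(0,0)}$ and has $\omega$-limit set*
$$\Gamma=\{(0,0)\}\cup\{(2^{-j/4},0):j\ge0\}.$$
*In particular, this piecewise $C^\infty$ expanding map has no acip.*

The last assertion follows from the first. If $\mu$ were an acip, integrating the time averages against $\mu$ would give $\mu=\delta_{(0,0)}$. Finiteness can fail as well.

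**Theorem 3.2.** *Let $M$ satisfy (1). There is a piecewise expanding map of class $C\{M\}$, whose pieces are rectangles, with infinitely many ergodic acips.*

Both theorems are proved in Section 4. They give examples in every dimension $d\ge2$: take the product with $d-2$ copies of the doubling map. An acip of the product projects to an acip of $f$. Conversely, the product of an ergodic acip of $f$ with Lebesgue measure is an ergodic acip, because the doubling map is mixing.

The next result shows that hypothesis (1) cannot be weakened.

**Theorem 3.3.** *Let $M$ be regular and suppose that (1) fails. Every piecewise expanding map of class $C\{M\}$ has at least one and at most finitely many ergodic acips. The union of their basins has full Lebesgue measure.*

Its proof occupies Section 5 and Sections A.3 and A.4. For $M_k=k!$ it is the result of [2, 14]. Together, the three theorems give a dichotomy.

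**Corollary 3.4.** *For a regular sequence $M$, the following are equivalent:*

*1) The class $C\{M\}$ is quasi-analytic.*

*2) Every piecewise expanding map of the square of class $C\{M\}$ has an acip.*

*3) No such map has infinitely many ergodic acips.*

## 4 Dynamics near a loop of discontinuities

Throughout this section $M$ satisfies (1) and $\lambda=2^{1/4}$. We construct a one-dimensional skeleton, then a family of traps along it, and finally the map.

**Example 4.1. The skeleton.** Let $U_0=(0,\frac9{10})$ and $U_1=(\frac9{10},\frac{11}{10})$. For each sign $\sigma=\pm$, put $T^\sigma(x)=\lambda x$ on $U_0$. On $U_1$, put
$$T^-(x)=\lambda(x-1),\qquad T^+(x)=\frac{2\lambda(x-1)}{x+1}.$$
All slopes lie in $[1.07,2]$.

A *node* is a pair of integers $v=(m,j)$ with $m\ge5$ and $0\le j<4m$. We call $m$ its *level*. Its position is
$$z_v=\frac{\lambda^{-j}}{1-2^{-m}}.$$
Let $v'=(m,j-1)$ if $j\ge1$, and $v'=(m,4m-1)$ if $j=0$. Put $v^\sigma=v'$, with one exception:
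$$(m,0)^+=(m+1,4m-1).$$
Substitution gives
$$T^\sigma(z_v)=z_{v^\sigma}. \tag{2}$$
Thus the nodes of level $m$ form a cycle of length $4m$, and $T^+$ provides an exit from this cycle to the next one. The set $Z$ of all positions accumulates exactly at $0$ and at the points $\lambda^{-j}$, $j\ge0$.

Let $\rho_m=4^{-m}/40$. When a quantity is indexed by levels, we also write $\rho_v$, $\ell_v$, and so on, for its value at the level of $v$. Distinct nodes satisfy
$$|z_v-z_w|\ge20\max(\rho_v,\rho_w). \tag{3}$$
To see this, let $v=(m,j)$. If $w$ has the same second coordinate, the distance is at least $\lambda^{-j}2^{-m-1}>4^{-m}/2$. Otherwise the ratio of the larger position to the smaller is at least $31\lambda/32>8/7$, so the distance is at least $z_v/8>2^{-m}/8>4^{-m}/2$. Exchanging $v$ and $w$ gives (3).

Define
$$I_v=(z_v-\rho_v,\,z_v+\rho_v),\qquad H_v=[z_v-\rho_v/2,\,z_v+\rho_v/2].$$
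The intervals $I_v$ are pairwise disjoint. We have $z_v\in(1,32/31]$ if $j=0$, and $z_v\in(2^{-m},0.87)$ otherwise. Hence each $I_v$ lies in $U_0$ or in $U_1$.

The only discontinuity near the nodes will be the line $y=0$. It must cut a trap in two independent directions. We achieve this with thin parallelograms whose two pairs of sides are made horizontal in turn by very small shears.

**Example 4.2. The traps.** Let $0<\ell_m\le\rho_m/12$ and $0\le\varepsilon_m<1$ be parameters, to be fixed below. To the node $v=(m,j)$ attach the following numbers. The columns are listed in the order in which a cycle visits them.

| $j \bmod 4$ | $0$ | $3$ | $2$ | $1$ |
|---|---|---|---|---|
| $\alpha_v$ | $1$ | $\lambda$ | $\lambda^2/2$ | $\lambda^3/2$ |
| $\beta_v$ | $1$ | $\lambda$ | $\lambda^2$ | $\lambda^3$ |
| $q_v$ | $1$ | $2$ | $1$ | $0$ |

Let $o_v=2-\varepsilon_m$ if $j=0$, and $o_v=0$ otherwise. Writing $\ell=\ell_m$, define the invertible affine chart
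$$\Phi_v(\xi,\eta)=\Big(z_v+\ell(\alpha_v\xi-\beta_v\eta),\ \ \ell^2\big(q_v\alpha_v\xi+(2-q_v)\beta_v\eta-o_v\big)\Big)$$
and the *box* $B_v=\Phi_v([-1,1]^2)$. Since $\alpha_v+\beta_v<3$, we have $B_v\subset H_v\times(-1,1)$.

At a point $(x,y)=\Phi_v(\xi,\eta)$, the sign of $y$ is that of $\xi$ if $j\equiv3\pmod4$, and that of $\eta$ if $j\equiv1\pmod4$. Accordingly, put
$$g_v^\sigma(\xi,\eta)=\begin{cases}(2\xi-\sigma,\ \eta)&j\equiv3,\\ (\xi,\ 2\eta-\sigma)&j\equiv1,\\ (\xi,\ \eta)&j\text{ even},\end{cases}
\qquad G_v^\sigma=\Phi_{v'}\circ g_v^\sigma\circ\Phi_v^{-1}.$$
Then $G_v^\sigma$ maps $B_v\cap\{\sigma y>0\}$ into $B_{v'}$. In the charts, every four steps apply the doubling map $D(\xi)=2\xi-\operatorname{sgn}\xi$ once to each coordinate.

The maps $G_v^\sigma$ are very close to homotheties. Indeed, if $(\xi',\eta')=g_v^\sigma(\xi,\eta)$, the table gives
$$\alpha_{v'}\xi'=\lambda\alpha_v\xi+e,\qquad \beta_{v'}\eta'=\lambda\beta_v\eta+e',$$
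where $(e,e')$ equals $(-\sigma\lambda^2/2,0)$, $(0,-\sigma)$ and $(0,0)$ in the three respective cases. Using the identity $y=2\ell^2\beta_v\eta+\ell q_v(x-z_v)-\ell^2o_v$, we obtain
$$G_v^\sigma(x,y)=\Big(z_{v'}+\lambda(x-z_v)+\ell A_v^\sigma,\ \ \lambda y+\lambda\ell(q_{v'}-q_v)(x-z_v)+\ell^2C_v^\sigma\Big). \tag{4}$$
Here $A_v^\sigma=e-e'$ and $C_v^\sigma=\lambda o_v-o_{v'}+2e'+q_{v'}A_v^\sigma$. For every choice of $\varepsilon_m$,
$$|A_v^\sigma|\le1,\qquad |C_v^\sigma|\le7,\qquad |q_{v'}-q_v|=1.$$

Finally, at $v=(m,0)$ the chart reads $x=z_v+\ell(\xi-\eta)$, $y=\ell^2(\xi+\eta-2+\varepsilon_m)$. The *hole*
$$O_m=B_{(m,0)}\cap\{y>0\}$$
is empty if $\varepsilon_m=0$. Otherwise it is a triangle, which shrinks to the point $(z_v,0)$ as $\varepsilon_m\to0$.

We now glue the maps (4) together. We also add a vertical push, whose purpose is to expel the orbits that do not follow the skeleton.

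**Example 4.3. The map.** For a smooth function on $\mathbb R$, let $\|\varphi\|_M=\sup_k\|\varphi^{(k)}\|_\infty/M_k$. Choose $\tau>0$ such that $\|\varphi\|_M\le\tau$ implies $|\varphi|,|\varphi'|\le1/100$. The sets
$$K=\overline Z\cup\bigcup_vH_v,\qquad E_m=\Big\{x\in[0,\tfrac{11}{10}]\setminus\bigcup_vI_v:\ \operatorname{dist}(x,Z)\ge\rho_m\Big\}$$
are compact, and $K\cap E_m=\emptyset$. Lemma A.1 provides functions $\chi_v$ and $\psi_m$ with values in $[0,1]$ such that:

- $\chi_v$ equals $1$ on $H_v$ and is supported in $I_v$;
- $\psi_m$ equals $1$ on $E_m$ and vanishes on $K$;
- $\|\chi_v\|_M$, $\|(x-z_v)\chi_v\|_M$ and $\|\psi_m\|_M$ are finite.

Fix a set $L\subset\{5,6,\dots\}$ of levels, and make three choices in the following order.

1) Take $c_m>0$ with $c_m\|\psi_m\|_M\le2^{-m}\tau$, and put $\kappa=\sum_mc_m\psi_m$.

2) Take a decreasing sequence with $0<\ell_m\le\min(c_m/10,\rho_m/12)$ and
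$$10\,\ell_m\sum_{v\text{ of level }m}\big(\|\chi_v\|_M+\|(x-z_v)\chi_v\|_M\big)\le2^{-m}\tau.$$

3) If $m\in L$, take $\varepsilon_m=0$. Otherwise take $\varepsilon_m>0$ so small that $(x,y)\mapsto(T^+(x),\lambda y)$ sends $O_m$ into $B_{(m+1,4m-1)}$.

The third choice is possible. By (2), the map in question sends $(z_{(m,0)},0)$ to the centre of $B_{(m+1,4m-1)}$, and that box does not depend on any $\varepsilon_k$.

Summing over the nodes with $v^\sigma=v'$, define
$$a^\sigma=\sum_v\ell_vA_v^\sigma\chi_v,\qquad b^\sigma=\sum_v\big(\lambda\ell_v(q_{v'}-q_v)(x-z_v)+\ell_v^2C_v^\sigma\big)\chi_v.$$
The functions $a^\sigma$, $b^\sigma$ and $\kappa$ have norm at most $\tau$. Moreover,
$$|a^\sigma|,\,|b^\sigma|\le\ell_v\ \text{ on }I_v,\qquad a^\sigma=b^\sigma=0\ \text{ outside }\bigcup_vI_v. \tag{5}$$
On the four *central pieces* $U_i\times\{0<\sigma y<1\}$, put
$$f(x,y)=\big(T^\sigma(x)+a^\sigma(x),\ \ \lambda y+b^\sigma(x)+\sigma\kappa(x)\big). \tag{6}$$
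Divide the rest of $X$ into finitely many small squares, the *outer pieces*. Send each of them into $B_{(5,1)}$ by a map $p\mapsto\lambda p+\text{const}$.

**Proposition 4.1.** *The map $f$ of Example 4.3 is piecewise expanding of class $C\{M\}$, and it has the following properties.*

*1) $f(B_v\cap\{\sigma y>0\})\subset B_{v^\sigma}$ for all $v$ and $\sigma$.*

*2) If $m\in L$, the average $\mu_m$ of the normalized Lebesgue measures on the boxes of level $m$ is an ergodic acip.*

*3) If $m\notin L$, the points whose orbit stays forever in the boxes of level $m$ form a null set.*

*Proof.* Analytic maps are of class $C\{M\}$ by Lemma A.1, so the branches (6) are of this class. They send the central pieces into $X$. Their derivative differs from a diagonal matrix with entries at least $1.07$ by a matrix of norm at most $0.03$. Hence they expand by a factor at least $1.04$. Their first coordinate is an increasing function of $x$, and their second is affine and increasing in $y$. They are therefore diffeomorphisms near the closures of the pieces.

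On $H_v$ we have $\chi_v=1$ and $\kappa=0$. Comparing (4) and (6), we get
$$f=G_v^\sigma\quad\text{on }H_v\times\{0<\sigma y<1\}\quad\text{whenever }v^\sigma=v'. \tag{7}$$
In the remaining case, $v=(m,0)$ and $\sigma=+$, we have $f(x,y)=(T^+(x),\lambda y)$ on this set. Together with the choice of $\varepsilon_m$, this proves 1).

Outside the hole, the return map $f^{4m}$ of $B_{(m,0)}$ is $D^m\times D^m$ in the chart $\Phi_{(m,0)}$. This map of $[-1,1]^2$ preserves Lebesgue measure and is mixing. If there is no hole, each step carries the normalized measure of one box to that of the next, and 2) follows. If there is a hole, it has positive area, so almost every orbit of $D^m\times D^m$ enters it. This proves 3). ∎

The vertical push $\kappa$ ensures that nothing else survives in the central pieces.

**Proposition 4.2.** *Let $(x_t,y_t)_{t\ge0}$ be an orbit that stays in the central pieces, and let $\sigma_t$ be the sign of $y_t$. There are nodes $v_t$ such that, for all $t$,*
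$$x_t\in I_{v_t},\qquad |y_t|<10\,\ell_{v_t},\qquad v_{t+1}=v_t^{\sigma_t}.$$
*If the levels of the $v_t$ are bounded, then $(x_t,y_t)\in B_{v_t}$ for all large $t$.*

The proof is in Section A.2. We can now read off the two theorems.

*Proof of Theorem 3.2.* Take $L=\{5,6,\dots\}$. The measures $\mu_m$ of Proposition 4.1 are ergodic acips with disjoint supports. ∎

*Proof of Theorem 3.1.* Take $L=\emptyset$ and $p\in\widetilde X$. If the orbit of $p$ visits an outer piece, it enters a box at the next step and remains in the boxes from then on. So in every case it eventually stays in the central pieces, and Proposition 4.2 applies to its tail.

Write $v_t=(m_t,j_t)$. The levels $m_t$ are non-decreasing. If they are bounded, the orbit eventually stays in the boxes of one level. By Proposition 4.1, this happens only for $p$ in a countable union of null sets.

For almost every $p$, therefore, $m_t\to\infty$, and the distance from $(x_t,y_t)$ to $(\lambda^{-j_t},0)$ tends to zero. The integer $j_t$ decreases by one at each step until it reaches $0$, and then jumps to $4m_t-1$. It takes every non-negative value infinitely often, so $\omega(p)=\Gamma$. The lengths of the successive descents tend to infinity. Hence, for each $J$, the times with $j_t<J$ have density zero, and $p$ belongs to the basin of $\delta_{(0,0)}$. ∎

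The limit set $\Gamma$ lies in $\Delta$. Typical orbits leave the vicinity of the origin along $\Gamma$, reach the vicinity of $(1,0)$, and are sent back, with return times tending to infinity. This resembles the loop of [4, Example 4.2] with time reversed.

## 5 Multiplicity and quasi-analyticity

In Section 4, a curve and its image could cross at infinitely many points, with angles tending to zero. Quasi-analyticity forbids this. Throughout this section, $M$ is regular, (1) fails, and $f$ is piecewise expanding of class $C\{M\}$.

A *ray* at $p$ is the germ of an arc with endpoint $p$. In orthonormal coordinates adapted to its tangent, it is the graph over $x\ge0$ of a function of class $C\{M\}$ defined near $0$. For two distinct rays with the same tangent direction, the difference of these functions is not flat. It is therefore of the form
$$cx^k+o(x^k),\qquad c\neq0,\ k\ge2. \tag{8}$$
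Thus distinct rays meet only at their origin. By compactness, two arcs intersect in finitely many points and sub-arcs, and any finite union of arcs is a finite graph.

Let $\Delta_1=\Delta$ and $\Delta_{n+1}=\Delta\cup\bigcup_i\big(\overline{X_i}\cap f_i^{-1}(\Delta_n)\big)$. The finite graph $f_i(\partial X_i)$ divides each arc of $\Delta_n$ into finitely many sub-arcs. By induction, $\Delta_n$ is a finite union of arcs. So $f^n$ is piecewise expanding of class $C\{M\}$, with discontinuity set $\Delta_n$ and expansion constant $\theta^n$.

The rays of $\Delta_n$ at a point divide its neighbourhood into sectors. Their number can grow exponentially with $n$, as it does at the corner in [4, Example 5.1]. Following Tsujii [14], we count them with weights.

**Definition 5.1. Weighted multiplicity.** Consider a sector of $\Delta_n$ at $p$ contained in $X$, and let $A$ be the derivative at $p$ of the corresponding branch of $f^n$. Give each of its two sides the weight $\|Au\|/|\det A|$, where $u$ is the unit tangent of that side. The *weighted multiplicity* $W_n$ is the supremum over $p$ of the sum of all these weights.

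**Proposition 5.2.** *If $\theta>5$, then $W_n\to0$.*

We prove this in Section A.3 by sorting the sectors according to the exponent $k$ in (8). The use of contact orders also comes from the analytic theory [2, 14]. The argument below needs only the finiteness of $k$. The passage from Proposition 5.2 to Theorem 3.3 is a bounded variation estimate, given in Section A.4.

## 6 Concluding Remarks

In the plane, the existence and finiteness of acips for all piecewise expanding maps of a regular class are equivalent to quasi-analyticity. The obstruction requires no complicated partition. It appears along one straight line, next to branches that are small perturbations of analytic ones.

Our examples have weak expansion and a very special position with respect to the discontinuities. This is consistent with the existence theorems of [7, 13] and with the generic result of [5]. A parallel situation holds for contractions, where the periodic case of [4] has been shown to be typical under various hypotheses [6, 9].

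The negative results hold in every dimension $d\ge2$, but Theorem 3.3 is planar. We do not know whether every piecewise real-analytic expanding map in dimension at least three has an acip. The construction of Section 4 cannot decide this, since it depends on cut-off functions.

## A Appendix

### A.1 Cut-off functions

The following construction is classical [8, Section 1.3].

**Lemma A.1.** *Let $M$ satisfy (1). Then analytic maps are of class $C\{M\}$. Moreover, if $K_0\subset V\subset\mathbb R$ with $K_0$ compact and $V$ open, there is $\chi\in C_c^\infty(V)$ with $0\le\chi\le1$, $\chi=1$ on $K_0$, and $\|\chi\|_M+\|x\chi\|_M<\infty$.*

*Proof.* By Kronecker's lemma, $\frac1k\sum_{j\le k}jM_{j-1}/M_j\to0$. The inequality of arithmetic and geometric means then gives $k!\,M_0/M_k\le1$ for large $k$. This proves the first claim.

Choose $d>0$ such that the closed $2d$-neighbourhood of $K_0$ lies in $V$. By (1), there are numbers $r_k>0$ with $\sum r_k<d$ and $r_k=4M_{k-1}/M_k$ for all large $k$. Let $\chi$ be the convolution of the indicator function of the $d$-neighbourhood of $K_0$ with the uniform probability measures on all the intervals $[0,r_k]$. It has the required values and support.

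Differentiating a convolution with the uniform measure on $[0,r]$ produces a difference quotient, which costs a factor at most $2/r$. Hence
$$\|\chi^{(k)}\|_\infty\le\frac{2^k}{r_1\cdots r_k}\le C\,2^{-k}M_k.$$
Since $M_{k-1}/M_k$ is bounded, Leibniz's rule gives $\|x\chi\|_M<\infty$ as well. ∎

### A.2 Proof of Proposition 4.2

We first describe the two ways in which an orbit can enter an interval $I_w$.

**Lemma A.2.** *Let $(x,y)$ lie in a central piece, let $\sigma$ be the sign of $y$, and suppose that $(x',y')=f(x,y)$ satisfies $x'\in I_w$.*

*1) If $x\in I_v$, then $w=v^\sigma$.*

*2) If $x$ belongs to no $I_v$, then $|y'|\ge10\,\ell_w$.*

*Proof.* 1) By (2), (5) and the bound on the slopes,
$$|x'-z_{v^\sigma}|\le2\rho_v+\ell_v\le3\rho_v\le12\rho_{v^\sigma}.$$
Therefore $|z_w-z_{v^\sigma}|<12\rho_{v^\sigma}+\rho_w$, and (3) forces $w=v^\sigma$.

2) Here $x'=T^\sigma(x)$ and $|y'|=\lambda|y|+\kappa(x)$. Let $m$ be the level of $w$, and suppose that $|x-z_v|<\rho_m$ for some node $v$. Then $x$ and $z_v$ lie in the same interval $U_i$, so $|z_{v^\sigma}-z_w|<3\rho_m$. By (3), $v^\sigma=w$. The level of $v$ is then at most $m$, so $\rho_v\ge\rho_m$ and $x\in I_v$, a contradiction.

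Thus $x\in E_m$, and $\kappa(x)\ge c_m\ge10\ell_m$. ∎

*Proof of Proposition 4.2.* **1)** Call a time $t$ *bad* if either $x_t$ belongs to no $I_v$, or $x_t\in I_v$ and $|y_t|\ge10\ell_v$. At a bad time, (5), (6) and $\kappa\ge0$ give
$$|y_{t+1}|\ge\lambda|y_t|-|b^{\sigma_t}(x_t)|\ge(\lambda-\tfrac1{10})|y_t|. \tag{9}$$
Note that $\lambda-\frac1{10}>1$.

The next time is bad too. This is clear unless $x_{t+1}\in I_w$ for some $w$. In that case, if $x_t$ belongs to no $I_v$, we apply part 2) of Lemma A.2. If $x_t\in I_v$, then $w=v^{\sigma_t}$ has level at least that of $v$, and (9) gives $|y_{t+1}|\ge10\ell_v\ge10\ell_w$.

Since $y_t\ne0$, a single bad time would force $|y_t|\to\infty$. So there is no bad time. With part 1) of Lemma A.2, this proves the first assertion.

**2)** Suppose that the levels are bounded. From some time on they equal a constant $m$, and $v_{t+1}=v_t'$. For such times, $d_t=|x_t-z_{v_t}|$ satisfies $d_{t+1}\ge\lambda d_t-\ell_m$. As $\lambda-\frac16>1$, one value $d_t>6\ell_m$ would make $d_t$ unbounded. Hence $d_t\le6\ell_m\le\rho_m/2$, that is, $x_t\in H_{v_t}$.

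By (7), the coordinates $(\xi_t,\eta_t)=\Phi_{v_t}^{-1}(x_t,y_t)$ now evolve under the maps $g_{v_t}^{\sigma_t}$. Each coordinate is acted on by $D$ once every four steps and is unchanged at the other steps. Both coordinates are bounded, since only finitely many charts occur. For $|\xi|>1$ we have $|D(\xi)|-1=2(|\xi|-1)$. It follows that $(\xi_t,\eta_t)\in[-1,1]^2$. ∎

### A.3 Proof of Proposition 5.2

**1) Wedges.** A *wedge* is the germ of a region between two distinct rays at a point, with opening angle in $[0,\pi)$. If the angle is positive, the wedge has *order* $1$ and its *width* is the angle. Otherwise its order and width are the numbers $k$ and $|c|$ of (8).

When a wedge of order $k$ is subdivided by rays, the parts have order at least $k$. The widths of the parts of order $k$ add up to the width of the wedge. A diffeomorphism with derivative $B$ preserves the order. For $k\ge2$ it multiplies the width by $|\det B|/\|Bu\|^{k+1}$, where $u$ is the common unit tangent.

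Outside finitely many vertices, $\Delta$ has only two opposite rays at each of its points. Hence there are constants $k_0\ge2$ and $C$ with two properties. First, $\Delta$ has at most $C$ rays at any point. Second, every wedge bounded by two rays of $\Delta$ has order at most $k_0$ and width in $[1/C,C]$.

**2) Generations.** Fix $p\in X$, and let the four quadrants at $p$ be the wedges of generation $0$. Given a wedge of generation $n$, cut it along the rays of $\Delta$ in its interior and discard the parts outside $X$. Map each remaining part by the branch of the piece containing it. The images are its *children*, of generation $n+1$. A part is *inner* if both of its sides are cutting rays. There are at most $C$ inner parts and at most two others.

A wedge $V$ of generation $n$ is the image of a wedge at $p$ under a branch of $f^n$, with derivative $A$ at $p$. On the closed arc of unit directions of $V$, put
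$$w_V(u)=\frac1{|\det A|\,\|A^{-1}u\|},\qquad S(V)=\max w_V.$$
The preimages of these wedges refine the sectors of $\Delta_n$ at $p$. So the total weight at $p$ in Definition 5.1 is at most $2\sum_VS(V)$.

Applying a further branch, with derivative $B$, multiplies the value of $w_V$ in the direction $u$ by $\|Bu\|/|\det B|\le1/\theta$. It multiplies the angle element by $|\det B|/\|Bu\|^2$. Consequently each of the following quantities is multiplied by at most $1/\theta$:

- the maximum of $w_V$ on a part;
- its angular integral, for a part of order $1$;
- its product with the width, for a part of order $k\ge2$.

For $k\le k_0$, let $S_k$ be the sum of $S(V)$ over the wedges of order $k$ in a given generation. Let $S_{k_0+1}$ be the same sum over all larger orders, and put $R_k=S_1+\dots+S_{k-1}$. A prime denotes the next generation.

**3) Order one.** Let $Q_1$ be the sum of the angular integrals of the $w_V$. On an arc shorter than $\pi$, the function $w_V$ has at most three intervals of monotonicity, so its variation is at most $3S(V)$. On an inner part of order $1$, its maximum is at most $C$ times its integral plus its variation there. Adding the two other parts, we get
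$$Q_1'\le Q_1/\theta,\qquad S_1'\le(5S_1+CQ_1)/\theta.$$

**4) Orders $2\le k\le k_0$.** Call a wedge of order $k$ *settled* if it is the image of an inner part, or the child of a settled wedge of the same order. Call it *free* otherwise. Let $F_k$ be the sum of $S(V)$ over the free wedges of order $k$. Let $Q_k$ be the sum of $S(V)\cdot\operatorname{width}(V)$ over the settled ones. Then
$$\begin{aligned}
F_k'&\le 2(F_k+R_k)/\theta,\\
Q_k'&\le\big(Q_k+C^2(F_k+R_k)\big)/\theta,\\
S_k'&\le\big(2S_k+CQ_k+(C+2)(F_k+R_k)\big)/\theta.
\end{aligned}$$
The first line holds because a free wedge comes from a non-inner part of a parent that is free or of lower order. For the second, widths of order $k$ add up within a settled parent of order $k$, while any other parent has at most $C$ inner parts, each of width at most $C$. For the third, a settled parent $V$ of order $k$ has at most $C\operatorname{width}(V)$ inner parts of order $k$, and every parent has at most $C+2$ parts.

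**5) Larger orders.** An inner part has order at most $k_0$. Therefore
$$S_{k_0+1}'\le2(S_{k_0+1}+R_{k_0+1})/\theta.$$

Arrange the quantities in the order $Q_1,S_1,F_2,Q_2,S_2,\dots,F_{k_0},Q_{k_0},S_{k_0},S_{k_0+1}$. The inequalities above are given by a fixed non-negative triangular matrix, with diagonal entries at most $5/\theta<1$. The initial vector is $(2\pi,4,0,\dots,0)$ for every $p$. All these quantities thus tend to zero uniformly in $p$, and so does $W_n$. ∎

### A.4 Proof of Theorem 3.3

Let $P$ be the transfer operator of $f$ on $L^1(X)$. Extend its values by zero outside $X$, and let $\operatorname{Var}$ denote the total variation of the distributional gradient on $\mathbb R^2$.

Take $g\in C_c^1(\mathbb R^2)$ and apply $P^n$ to its restriction to $X$. The result is a sum over the components $Y$ of $X\setminus\Delta_n$ of the functions $g/|\det Df^n|$, transported to $f^n(Y)$. Adding their interior variations and their boundary jumps gives
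$$\operatorname{Var}(P^ng)\le\theta^{-n}\!\int\|\nabla g\|+C_n\|g\|_1+\sum_Y\int_{\partial Y}|g|\,\omega_Y\,ds. \tag{10}$$
Here $\omega_Y=\|Df^nu\|/|\det Df^n|$, computed with the branch on $Y$ and the unit tangent $u$ of $\partial Y$. An edge with $Y$ on both sides is counted twice.

Each $p\in\Delta_n$ is the centre of a disc in which $\Delta_n$ consists of its rays at $p$. We may take the disc so small that each ray is a graph of slope at most $1$ over its tangent, and each weight $\omega_Y$ is at most twice its value at $p$. For a $C^1$ function $h$ supported in the disc, integration in the direction normal to that tangent gives
$$\int_{\text{ray}}|h|\,ds\le2\int\|\nabla h\|.$$
Cover $\Delta_n$ by finitely many such discs. Take smooth functions $\varphi_i\ge0$ supported in them, with sum equal to $1$ on $\Delta_n$ and at most $1$ everywhere. Applying the last inequality to $h=\varphi_ig$, we bound the final term of (10) by $4W_n\int\|\nabla g\|+C_n'\|g\|_1$. By mollification and lower semicontinuity,
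$$\operatorname{Var}(P^ng)\le(\theta^{-n}+4W_n)\operatorname{Var}(g)+C_n''\|g\|_1$$
for every $g$ of bounded variation supported in $X$.

Proposition 5.2 applies to a sufficiently high iterate of $f$. So for some $n$ the first coefficient is smaller than one. The operator $P$ is a contraction of $L^1(X)$, and bounded subsets of $BV$ are relatively compact in $L^1(X)$. Under these conditions, the theorem of Ionescu Tulcea and Marinescu [17] shows that the Cesàro averages of the powers of $P^n$ converge strongly in $L^1$ to a projection of finite rank. The same then holds for $P$.

In particular, the averages of $P^t1$ converge to a non-zero invariant function $h\ge0$, and the invariant densities span a finite-dimensional space. Restricting an invariant density to an invariant set gives an invariant function. Hence there are finitely many ergodic acips, and every acip is a convex combination of them.

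Let $N$ be the complement of the union of their basins. This set is invariant up to a null set, so its Lebesgue measure equals $\int_NP^t1$ for every $t$. Averaging over $t$, it equals $\int_Nh$, which is zero by Birkhoff's theorem. ∎
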